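\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\ip}[1]{\left\langle#1\right\rangle}
\newcommand{\Real}{\mathbb R}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Lie}{\mathcal L}
\newcommand{\RP}{\mathbb{RP}^2}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Bal}{Bal}

\begin{document}

\title[Generic bubbling of harmonic maps]{Generic bubbling of harmonic maps from surfaces and finiteness of minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a closed manifold of dimension at least five with a generic smooth metric. We prove that if a sequence of harmonic maps with bounded energy from a generic closed Riemann surface to $N$ develops a bubble, then a subsequence consists of branched covers of one minimal sphere. We also prove that $N$ contains only finitely many closed branched minimal surfaces of bounded genus and area. Both results come from an obstruction that holds across any configuration of necks and ghost bubbles. As an application, we describe the space of harmonic spheres in $N$ and show that their energies form a discrete set.
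\end{abstract}

\maketitle

\section{Introduction}

Let $(N,h)$ be a closed Riemannian manifold of dimension $n$ and let $\Sigma$ be a closed connected Riemann surface. We consider harmonic maps $u_i:\Sigma\to N$ such that

(U1) the energies $E(u_i)=\frac12\int_\Sigma\abs{du_i}^2$ are bounded;

(U2) no subsequence converges smoothly.

A subsequence converges to a bubble tree \cite{SU,Par}. The nonconstant pieces of the tree are joined by unions of annular necks and ghost bubbles. Yin \cite{Yin2} called these generalized neck domains, proved a gradient bound on them, and used it to control the index and nullity of $u_i$. Such results describe a bubbling sequence once it is given. Behind them lies the question of which bubbling sequences exist.

There is one obvious construction. If $\omega:S^2\to N$ is a nonconstant harmonic map and $f_i:\Sigma\to S^2$ are degenerating holomorphic maps of fixed degree, then $\omega\circ f_i$ satisfies (U1) and (U2). Trees of any depth, with ghost bubbles, arise in this way. In the other direction, obstructions are known for one bubble attached by one neck. They restrict the two tangent planes at the touching point \cite{Yin1,QY}. Rupflin \cite{Rup} proved obstructions of this kind that allow branching, and deduced that in a generic three-manifold the energies of harmonic spheres do not accumulate at twice the lowest one.

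Our first theorem says that for generic data the obvious construction is the only one. A property is \emph{generic} if it holds on a residual subset of Teichm\"uller space, or of the space $\mathcal M$ of smooth metrics on $N$ with the $C^\infty$ topology.

\begin{thm}\label{thm:main}
Let $n\geq5$ and $\gamma\geq0$. For a generic Riemann surface $\Sigma$ of genus $\gamma$, the following holds for a generic metric $h$ on $N$. Every sequence of harmonic maps satisfying (U1) and (U2) has a subsequence of the form
\[
u_i=\omega\circ f_i,
\]
where the maps $f_i:\Sigma\to S^2$ are holomorphic and $\omega:S^2\to N$ is a fixed harmonic map. The map $\omega$ is an embedding or the double cover of an embedded $\RP$.
\end{thm}

In particular, the harmonic maps of bounded energy that are not weakly conformal form a precompact set in $C^\infty$. For weakly conformal maps we can let the domain vary and degenerate freely. By a \emph{minimal map} we mean a nonconstant weakly conformal harmonic map from a closed connected Riemann surface, that is, a branched minimal immersion. Its energy equals its area. From now on, a \emph{minimal surface} is closed, connected and embedded, but need not be orientable.

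\begin{thm}\label{thm:finite}
Let $n\geq5$, $\gamma\geq0$ and $\Lambda>0$. For every $h$ in an open and dense subset of $\mathcal M$, there are finitely many disjoint minimal surfaces in $(N,h)$ such that every minimal map of genus at most $\gamma$ and area at most $\Lambda$ is a branched cover of one of them.
\end{thm}

By the theorems of Moore \cite{Moo06} and White \cite{Whi17,Whi19}, for a generic metric and $n\ge5$ every minimal map covers an embedded surface without Jacobi fields. This makes the set of images countable (compare \cite{Sun}). It does not make it finite, because distinct surfaces might converge to a tree of \emph{branched} covers of one surface. Generic finiteness is known for embedded hypersurfaces of bounded index under curvature or area assumptions \cite{Sha,Car,CKM}, where no branching occurs. Unbranched covers are generically nondegenerate \cite{Moo07,Whi17}. For pseudoholomorphic curves, branched covers are handled by Wendl's super-rigidity theorem \cite{Wen}. The analogue of that theorem is false here: for an open set of metrics some branched cover has a normal Jacobi field (Section \ref{sub:example}).

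We therefore look for a finer obstruction. Let $S$ be a minimal surface and let $\varphi$ be an eigensection of its Jacobi operator, pulled back to a branched cover $f$. Summing the Hopf differential of $\varphi$ over the sheets of $f$ gives a quadratic differential on $S$ with at most simple poles. If it has no poles, we call the eigenvalue \emph{balanced} (Definition \ref{defn:bal}).

\begin{thm}\label{thm:obstruction}
Let $S$ be a minimal surface in $(N,h)$, where $n\geq3$ and $h$ is arbitrary.

(1) The balanced eigenvalues of $S$ form a set of measure zero in $\Real$.

(2) If there are minimal maps of bounded genus and area whose images converge to $S$ but are not contained in $S$, then $0$ is a balanced eigenvalue.
\end{thm}

A conformal change of $h$ shifts the Jacobi operator by a constant, so (1) and (2) together rule out such sequences for generic $h$. For (2), we test the harmonic map equation with area preserving vector fields of $S$. This treats a whole generalized neck domain at once, whatever its shape. For (1), we show that a balanced eigenvalue is a critical value of the Rayleigh quotient when the branch values are allowed to move, and we apply Sard's theorem. The main further step for Theorem \ref{thm:main} is that, on a generic Riemann surface, the Hopf differential is \emph{quadratically} small in the distance to $S$ (Proposition \ref{prop:hopf}).

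Producing a Jacobi field from a collapsing sequence is a standard idea; see for example \cite{Sha}. The balancing condition is a form of Almgren's inner variation identity for multivalued functions \cite{Alm}. Critical points of eigenvalues under motion of branch points were studied by Taubes and Wu \cite{TW} for double covers of the round sphere.

\begin{rem}
(1) We do not settle Theorems \ref{thm:main} and \ref{thm:finite} for $n=3,4$. In these dimensions generic minimal immersions may intersect, and for minimal maps our argument excludes only limits with embedded support.

(2) The genus bound in Theorem \ref{thm:obstruction} cannot be dropped, in view of the doublings constructed by Chu and Stern \cite{CS} in generic three-manifolds.
\end{rem}

As an application, we describe all harmonic spheres. Let $\mathrm{Rat}_d$ be the space of rational maps of degree $d$.

\begin{cor}\label{cor:spheres}
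Let $n\geq5$ and let $h$ be generic. For each $\Lambda$, the space of nonconstant harmonic maps $S^2\to N$ with energy at most $\Lambda$ is a finite disjoint union of copies of the spaces $\mathrm{Rat}_d$. The set of energies of harmonic spheres is closed and discrete.
\end{cor}

This is the counterpart for generic smooth metrics of the conjecture of Simon and Lin for analytic metrics; see \cite{Rup}.

Section \ref{sec:covers} recalls the known results we need and studies balanced eigenvalues. Section \ref{sec:estimates} contains the estimates for maps close to a minimal surface. The main theorems are proved in Section \ref{sec:proof} and the corollary in Section \ref{sec:app}. The transversality arguments for non-conformal maps are in the appendix.

\section{Bubble trees and branched covers}\label{sec:covers}

For a map $u$ from a Riemann surface, let $\Psi(u)$ be the traceless part of $u^*h$ and put
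\[
\eta(u)=\int\abs{\Psi(u)}.
\]
This integral is conformally invariant. If $u$ is harmonic on a closed surface $\Sigma$, then $\Psi(u)$ is twice the real part of the Hopf differential. It lies in the finite dimensional space $\mathcal H(\Sigma)$ of real parts of holomorphic quadratic differentials. For a section $\varphi$ of a bundle with metric and connection, $T(\varphi)$ denotes the traceless part of the symmetric tensor $\ip{\nabla\varphi\otimes\nabla\varphi}$.

\subsection{Known results}

\begin{thm}[Bubble tree convergence]\label{thm:tree}
Let $h_i\to h$ in $\mathcal M$ and let $u_i:\Sigma_i\to(N,h_i)$ be nonconstant harmonic maps with bounded energy. Assume that they are minimal maps of bounded genus, or that $\Sigma_i=\Sigma$ is fixed. After passing to a subsequence, there are a closed, possibly disconnected Riemann surface $\hat\Sigma$, a finite set $P\subset\hat\Sigma$, a harmonic map $\hat u:\hat\Sigma\to(N,h)$ that is nonconstant on each component, and embeddings $\iota_i$ into $\Sigma_i$ of compact sets exhausting $\hat\Sigma\setminus P$, such that:

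(T1) the pulled back conformal structures and the maps $u_i\circ\iota_i$ converge locally smoothly on $\hat\Sigma\setminus P$ to the given structure and to $\hat u$;

(T2) for each neighborhood of $\hat u(P)$ there is a compact $K\subset\hat\Sigma\setminus P$ such that $u_i(\Sigma_i\setminus\iota_i(K))$ lies in this neighborhood for large $i$;

(T3) if $\Sigma_i=\Sigma$, then $u_i$ converges to a harmonic map $u_\infty$ away from a finite concentration set $P_0$. If $u_\infty$ is nonconstant, it is one component of $\hat u$. The other components are spheres, and there is at least one if $P_0\neq\emptyset$.
\end{thm}

See \cite{Par} for a fixed domain and \cite{CT,Zhu} for degenerating domains, where the necks have zero length because the Hopf differential vanishes. The proofs use only bounds on the geometry of the target, so they allow $h_i\to h$. We have discarded all constant components. Thus $\Sigma_i\setminus\iota_i(K)$ is the union of the generalized neck domains, which may here have positive genus. Note that $\hat u(\hat\Sigma)$ is the Hausdorff limit of $u_i(\Sigma_i)$, so it is connected.

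A minimal surface is \emph{nondegenerate} if it has no nonzero normal Jacobi field.

\begin{thm}[Moore, White]\label{thm:MW}
Let $n\geq5$. For a generic metric, every minimal map is a branched cover of a minimal surface, every minimal surface is nondegenerate, and distinct minimal surfaces are disjoint.
\end{thm}

Indeed, a minimal map is a branched cover of a somewhere injective branched minimal immersion, whose domain may be nonorientable \cite{GOR,Moo06}. Generically the latter has no branch points, by the Main Theorem of \cite{Moo06} and its nonorientable version there. Generically it is nondegenerate \cite{Whi17}. Finally, when $n\geq5$, generically every minimal immersion of a closed, possibly disconnected surface that has an injective point on each component is an embedding \cite{Whi19}.

\subsection{Balanced eigenvalues}

Let $S$ be a minimal surface with induced metric $g$, normal bundle $\nu$ and second fundamental form $\II$. Its Jacobi operator is $L=\nabla^*\nabla-W$, where $W$ is a symmetric endomorphism of $\nu$.

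A \emph{cover} is a conformal branched covering $f:\hat\Sigma\to S$ from a closed, possibly disconnected Riemann surface. A \emph{$\lambda$-eigensection} is a smooth section $\varphi$ of $f^*\nu$ with
\begin{equation}\label{eqn:eigen}
\nabla^*\nabla\varphi=\tfrac12\abs{df}^2(W+\lambda)\varphi .
\end{equation}
For a covariant tensor $R$ on $\hat\Sigma$, let $f_*R$ be the sum of its pullbacks under the local inverses of $f$. It is defined on $S$ away from the branch values.

\begin{defn}\label{defn:bal}
The set $\Bal(S)$ of balanced eigenvalues consists of all $\lambda$ for which there are a cover $f$ and a $\lambda$-eigensection $\varphi\not\equiv0$ such that $f_*T(\varphi)$ is bounded.

For a Riemann surface $\Sigma$, the set $\Bal(S,\Sigma)$ consists of $\Bal(S)$ and of all $\lambda$ for which there are a cover with $\Sigma$ as one component, a $\lambda$-eigensection $\varphi\not\equiv0$ and $\psi\in\mathcal H(\Sigma)$ such that $f_*(T(\varphi)-\psi)$ is bounded. Here $\psi$ is extended by zero to the other components.
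\end{defn}

\begin{lem}\label{lem:residue}
Let $\varphi$ be an eigensection, possibly zero, let $\psi\in\mathcal H(\hat\Sigma)$ and put $R=f_*(T(\varphi)-\psi)$. In a complex coordinate $\zeta$ centered at any $z\in S$,
\[
R=\re\big((c/\zeta+O(1))\,d\zeta^2\big)\qquad\text{for some }c\in\mathbb C.
\]
If $X_r$ are smooth vector fields supported in $\{\abs\zeta\leq2r\}$ with $\abs{X_r}+r\abs{\nabla X_r}\leq C$ and $d\zeta(X_r(z))=v$, then
\begin{equation}\label{eqn:residue}
\lim_{r\to0}\int_S\ip{\Lie_{X_r}g,R}=-4\pi\re(cv).
\end{equation}
\end{lem}

\begin{proof}
Near a preimage of $z$, choose a coordinate $w$ with $\zeta=w^m$. Use an orthonormal frame of $\nu$ whose connection form vanishes at $z$. The pulled back connection form is $O(\abs w^{2m-1})$, and \eqref{eqn:eigen} gives $\triangle\varphi=O(\abs w^{2m-2})$. So the Taylor polynomial of $\varphi$ of degree $2m-1$ is harmonic. It follows that
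\[
T(\varphi)-\psi=\re\big((p(w)+O(\abs w^{2m-1}))\,dw^2\big)
\]
with a holomorphic polynomial $p$. We have $dw^2=m^{-2}w^{2-2m}d\zeta^2$, so the error term is bounded. The sum of $w^{k+2-2m}$ over the $m$ roots of $\zeta$ vanishes unless $m$ divides $k+2$, and then it is a multiple of $\zeta^l$ with $l\geq-1$. This proves the first claim.

If $R=\re(q\,d\zeta^2)$ and $\xi=d\zeta(X_r)$, the integral in \eqref{eqn:residue} is $4\re\int q\,\partial_{\bar\zeta}\xi\,dxdy$. The term $c/\zeta$ contributes $-4\pi\re(cv)$ and the bounded term contributes $O(r)$.
\end{proof}

\subsection{Moving the branch values}\label{sub:moving}

Let $f$ be a cover and let $Z=\{z_1,\dots,z_k\}$ contain its branch values. Choose disjoint coordinate disks around these points. For small $t\in\mathbb C^k$, choose diffeomorphisms $F_t$ of $S$, smooth in $t$ and supported in the disks, such that $F_0$ is the identity and $F_t$ is the translation by $t_l$ on a fixed neighborhood of $z_l$. Then $f_t=F_t\circ f$ is a cover for the pulled back conformal structure on $\hat\Sigma$. This structure is smooth in $t$ and independent of $t$ near $f^{-1}(Z)$.

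For given degree and $Z$ there are finitely many covers up to isomorphism. Hence \emph{countably many families $f_t$ contain all covers of $S$}. A tangent vector to the parameter space at $t$ corresponds to a vector field $X$ on $S$ that is constant in the coordinates near $F_t(Z)$.

Equation \eqref{eqn:eigen} is the Euler--Lagrange equation of
\[
J_\lambda(f,\varphi)=\int_{\hat\Sigma}\abs{\nabla\varphi}^2-\tfrac12\abs{df}^2\ip{(W+\lambda)\varphi,\varphi}.
\]

\begin{lem}\label{lem:variation}
Let $\varphi$ be a $\lambda$-eigensection, possibly zero, let $\psi\in\mathcal H(\hat\Sigma)$, and assume that $f_*(T(\varphi)-\psi)$ is bounded. If $f$ is deformed by a vector field $X$ that is constant near $Z$, then
\[
\dot J_\lambda=-\int_S\ip{\Lie_Xg,f_*\psi}.
\]
\end{lem}

Up to a universal factor, the right hand side is the usual pairing of $\psi$ with the variation of the conformal structure of $\hat\Sigma$ in Teichm\"uller space.

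\begin{proof}
By \eqref{eqn:eigen}, $\dot J_\lambda$ does not depend on how $\varphi$ is deformed, and we use parallel transport. Put $\ell(X)=\dot J_\lambda+\int\ip{\Lie_Xg,f_*\psi}$. Differentiating the conformal structure, the connection and the potential term gives
\begin{align*}
\ell(X)={}&-\int_S\ip{\Lie_Xg,f_*(T(\varphi)-\psi)}\\
&+O\Big(\int_{\hat\Sigma}\abs X\abs\varphi\abs{\nabla\varphi}\abs{df}+(\abs X+\abs{\nabla X})\abs\varphi^2\abs{df}^2\Big).
\end{align*}
If $X$ vanishes near $Z$, its flow lifts to $\hat\Sigma$. The deformation is then a reparametrization together with a variation of $\varphi$, so $\ell(X)=0$. In general, therefore, $\ell(X)=\ell(\chi_rX)$, where $\chi_r$ is a standard cutoff equal to one within distance $r$ of $Z$. The right hand side above, evaluated on $\chi_rX$, tends to zero as $r\to0$.
\end{proof}

\subsection{General Riemann surfaces}

We call a Riemann surface $\Sigma$ of positive genus \emph{general} if

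(G1) for every cover $f:\Sigma\to S^2$ or $f:\Sigma\to\RP$ and every nonzero $\psi\in\mathcal H(\Sigma)$, the tensor $f_*\psi$ is unbounded;

(G2) there are no nonzero meromorphic $1$-forms $\alpha,\beta$ on $\Sigma$ such that the quadratic differential $\alpha\beta$ is holomorphic and $\alpha+\bar\beta$ is exact outside a finite set.

By uniformization, (G1) does not depend on the metric chosen on $S^2$ or $\RP$.

\begin{lem}\label{lem:general}
A generic Riemann surface of genus $\gamma\geq1$ is general.
\end{lem}

\begin{proof}
The critical values of a smooth map between manifolds form a $\sigma$-compact set of measure zero, hence a meager set.

Each family $f_t$ of connected covers of genus $\gamma$ of the round $S^2$ or $\RP$, with a marking, defines a smooth map $\tau$ from its parameter space to Teichm\"uller space. If $f_*\psi$ is bounded, Lemma \ref{lem:variation} with $\varphi=0$ shows that $\psi$ annihilates the image of $d\tau$. So (G1) holds at every common regular value of these countably many maps.

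Now consider a pair $\alpha,\beta$ as in (G2). At a pole of one form, the other vanishes to at least the same order. Exactness then forces all residues to vanish. So the forms have classes $a,b\in H^1(\Sigma,\mathbb C)$, and $\bar b=-a$. Fix the number and the orders of the poles. The possible data $(\Sigma,\alpha,\beta)$ form a locally closed real analytic subset of a vector bundle over the Teichm\"uller space of pointed surfaces. This set is a countable union of smooth manifolds. It suffices to show that on each of them the map to the Teichm\"uller space of $\Sigma$ is nowhere a submersion.

Take a smooth curve of such data. Trivialize it so that the poles, and the complex structure near them, are fixed. By the bilinear relation, $\dot a\cup b$ and $\int\dot\alpha\wedge\beta$ differ by a multiple of the sum of the residues of $\beta\int\dot\alpha$. This form is holomorphic near each pole of $\alpha$. It is also holomorphic near each pole of $\beta$, if the primitive is chosen to vanish there. Hence $\dot a\cup b=\int\dot\alpha\wedge\beta$, and likewise $\dot b\cup a=\int\dot\beta\wedge\alpha$. Differentiating $\alpha\wedge\beta=0$ shows that these two numbers are equal. Since $\bar b=-a$, they are also complex conjugate. So they are real.

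On the other hand, if $\mu$ is the Beltrami differential of the curve, then $\dot\alpha^{0,1}=\mu\alpha$. Thus $\int\dot\alpha\wedge\beta$ is the complex linear pairing of $\mu$ with the nonzero holomorphic differential $\alpha\beta$. The class of $\mu$ is therefore confined to a real hyperplane.
\end{proof}

The next proposition contains Theorem \ref{thm:obstruction}(1).

\begin{prop}\label{prop:sard}
The set $\Bal(S)$ has measure zero. If $\Sigma$ is general and $S$ is diffeomorphic to $S^2$ or $\RP$, then $\Bal(S,\Sigma)$ has measure zero.
\end{prop}

\begin{proof}
It suffices to treat one family $f_t$. Identify the bundles $f_t^*\nu$ by orthonormal frames over the disks, and consider
\[
\mathcal R(t,\varphi)=J_0(f_t,\varphi)\Big/\int_{\hat\Sigma}\tfrac12\abs{df_t}^2\abs\varphi^2,\qquad\varphi\in W^{1,2}\setminus\{0\}.
\]
This function is smooth. Let $t$ range over any submanifold $Y$ of the parameter space. At a critical point with value $\lambda$, the Hessian differs from a positive multiple of the elliptic form $J_\lambda$ by a form of finite rank, so it is Fredholm. By the Lyapunov--Schmidt reduction, the nearby critical points lie on a smooth finite dimensional submanifold. They are critical for the restriction of $\mathcal R$ to it. By Sard's theorem and separability, the critical values of $\mathcal R$ on $Y\times(W^{1,2}\setminus\{0\})$ have measure zero.

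A nonzero $\lambda$-eigensection is critical in the variable $\varphi$, with value $\lambda$. There $\partial_t\mathcal R$ is a multiple of $\dot J_\lambda$. If $(f_t)_*T(\varphi)$ is bounded, this vanishes by Lemma \ref{lem:variation}. Taking for $Y$ the whole parameter space proves the first claim.

For the second, let $\tau(t)$ be the point of Teichm\"uller space given by the distinguished component. Let $j$ be one of the countably many points that represent $\Sigma$. We claim that $j$ is a regular value of $\tau$. Suppose that $\tau(t)=j$ and that $\psi\in\mathcal H(\Sigma)$ annihilates the image of $d\tau$. Then $\int\ip{\Lie_Xg,(f_t)_*\psi}=0$ for all $X$ that are constant near $F_t(Z)$. By Lemma \ref{lem:residue}, $(f_t)_*\psi$ is bounded, and (G1) gives $\psi=0$. So $Y=\tau^{-1}(j)$ is a submanifold. Along $Y$ the right hand side in Lemma \ref{lem:variation} vanishes, and we conclude as before.
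\end{proof}

\subsection{An example}\label{sub:example}

The proposition fails without the balancing condition. Any $N$ with $n\geq3$ contains a copy of $S^2\times B^{n-2}$. Choose a metric that equals $(1-\abs y^2/4)(g_{S^2}+dy^2)$ there. Then $S=\{y=0\}$ is minimal, and $L=-\triangle-\frac12$ is invertible.

Consider double covers of $S$ branched over two points, and sections that are odd under the deck transformation. The lowest eigenvalue is $\frac34-\frac12>0$ for antipodal points. It tends to $-\frac12$ as the points approach each other, because a short slit has small capacity. So the eigenvalues fill an interval. The sign change persists for all nearby metrics, and each of them has a branched double cover with a nonzero normal Jacobi field.

\section{Various estimates near a minimal surface}\label{sec:estimates}

In this section, constants depend on $(N,h,S)$ and on the energy bound. They are uniform for a convergent sequence of metrics for which $S$ is minimal.

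\subsection{Two integral estimates}

Identify a neighborhood of $S$ with a neighborhood of the zero section of $\nu$ by the exponential map. The normal connection splits a tangent vector $v$ at $b\in\nu_a$ into $v'\in T_aS$ and $v''\in\nu_a$. The Jacobi equation along normal geodesics gives
\begin{equation}\label{eqn:metric}
h(v,v)=g_b(v',v')+\abs{v''}^2+O(\abs b^2\abs v^2),\qquad g_b=g-2\ip{\II,b}.
\end{equation}
The error is a smooth tensor that vanishes to second order on $S$.

Let $u$ be a harmonic map from a closed surface into this neighborhood. Write $u=\exp_AB$, where $A$ maps to $S$ and $B$ is a section of $A^*\nu$. Put $\Psi=\Psi(u)$, $\eta=\eta(u)$ and
\[
Q=\abs{\nabla B}^2+\abs B^2\abs{du}^2,\qquad\delta^2=\int Q .
\]
For nonconstant $u$, we have $\delta=0$ exactly when $u$ maps into $S$.

At each point take a polar decomposition $dA=\Theta\Pi$, where $\Theta$ is an isometry onto $(T_AS,g_B)$ and $\Pi$ is symmetric and nonnegative. Choose $\Theta$ measurably where $dA$ is singular. By \eqref{eqn:metric}, the traceless part of $\Pi^2=A^*g_B$ is $\Psi-T(B)+O(\abs B^2\abs{du}^2)$. For a symmetric form $\kappa$ on $T_AS$ we have $\tr A^*\kappa=\ip{\Theta^*\kappa,\Pi^2}$. Hence
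\begin{equation}\label{eqn:algebra}
\tr A^*\kappa=\ip{\Theta^*\kappa,\Psi-T(B)}+O\big((\abs{\tr_{g_B}\kappa}+\abs\kappa\abs B^2)\abs{du}^2\big).
\end{equation}
This holds at every point, including those in necks and ghost bubbles.

\begin{lem}\label{lem:stress}
If $X$ is a divergence free vector field on $S$, then
\[
\abs{\int\ip{\Theta^*\Lie_Xg,\Psi-T(B)}}\leq C\norm X_{C^1}\int_{A^{-1}(\operatorname{supp}X)}\abs B\abs\Psi+\abs B\abs{du}\,Q^{1/2}.
\]
\end{lem}

\begin{proof}
Let $\tilde X$ be the horizontal lift of $X$ to $\nu$. Since $u$ is harmonic, $\int\tr u^*(\Lie_{\tilde X}h)=0$. The flow of $\tilde X$ is parallel transport. It preserves the fiber metric, and it changes $v''$ to first order by the normal curvature of $(X,v')$ applied to $b$. So \eqref{eqn:metric} gives
\[
(\Lie_{\tilde X}h)(v,v)=\kappa(v',v')+O\big(\norm X_{C^1}(\abs b\abs v\abs{v''}+\abs b^2\abs v^2)\big).
\]
Here $\kappa=\Lie_Xg-2\ip{\Lie_X\II,b}$, and $\Lie_X\II$ is formed with the normal connection.

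We have $\tr_g\Lie_Xg=0$. Differentiating $\tr_g\II=0$ gives $\tr_g\Lie_X\II=\ip{\Lie_Xg,\II}$. Since $g_b^{-1}=g^{-1}+2\ip{\II,b}+O(\abs b^2)$, the terms of $\tr_{g_b}\kappa$ that are linear in $b$ cancel. Thus $\tr_{g_b}\kappa=O(\norm X_{C^1}\abs b^2)$. Now apply \eqref{eqn:algebra}, and use $\abs{T(B)}\leq C\abs{du}Q^{1/2}$ to replace $\kappa$ by $\Lie_Xg$.
\end{proof}

\begin{lem}\label{lem:cacc}
There is $r_0>0$ such that if $\norm B_\infty\leq r_0$, then
\begin{equation}\label{eqn:global}
\delta^2\leq C\norm B_\infty^2+C\norm B_\infty\eta .
\end{equation}
Moreover, for each smooth function $\chi$ supported in a disk of radius $r_0$ in $S$,
\begin{equation}\label{eqn:local}
\int(\chi\circ A)^2Q\leq C\int\abs B^2\abs{\nabla(\chi\circ A)}^2+C\norm B_\infty\eta .
\end{equation}
\end{lem}

\begin{proof}
The gradient of $\rho=\abs b^2/2$ generates the dilations of the fibers. Since $2\nabla^2\rho=\Lie_{\nabla\rho}h$, \eqref{eqn:metric} gives
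\[
\nabla^2\rho(v,v)=\abs{v''}^2-\ip{\II(v',v'),b}+O(\abs b^2\abs v^2).
\]
By harmonicity and \eqref{eqn:algebra} with $\kappa=\ip{\II,B}$,
\[
\triangle(\rho\circ u)\geq\tfrac12\abs{\nabla B}^2-C\abs B^2\abs{du}^2-C\abs B\abs\Psi .
\]
Integration gives \eqref{eqn:global}. Write $\chi$ for $\chi\circ A$. Testing with $\chi^2$ gives
\begin{equation}\label{eqn:cacc}
\int\chi^2Q\leq C\int\abs B^2\abs{\nabla\chi}^2+C\int\chi^2\abs B^2\abs{du}^2+C\norm B_\infty\eta,
\end{equation}
with $C$ independent of $r_0$.

Let $d$ be the distance from $u$ to the center of the disk. On the support of $\chi$ we have $d\leq2r_0$ and $\triangle d^2\geq\abs{du}^2$. For $\xi=\chi\abs B$ this yields
\[
\int\xi^2\abs{du}^2\leq8r_0\int\abs\xi\abs{\nabla\xi}\abs{du},\qquad\text{so}\qquad\int\xi^2\abs{du}^2\leq64r_0^2\int\abs{\nabla\xi}^2 .
\]
For small $r_0$, this absorbs the middle term of \eqref{eqn:cacc}.
\end{proof}

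\subsection{The size of the Hopf differential}

\begin{defn}
Let $h_i\to h$ be metrics for which $S$ is minimal. Nonconstant $h_i$-harmonic maps $u_i$ with bounded energy \emph{collapse onto $S$} if $\sup\dist(u_i,S)\to0$ and one of the following holds:

(C1) they are minimal maps of bounded genus;

(C2) they are defined on a fixed general $\Sigma$, $\eta(u_i)\to0$, and $S$ is diffeomorphic to $S^2$ or $\RP$.
\end{defn}

In both cases, the limit $\hat u$ in Theorem \ref{thm:tree} is a cover of $S$. We write $A_i,B_i,\delta_i,\eta_i$ and so on for the quantities attached to $u_i$. A vector field that is divergence free for $g$ becomes divergence free for the metric $g_i$ induced by $h_i$ after multiplication by the ratio of the area elements. This ratio tends smoothly to one, and we make this correction without further mention.

\begin{prop}\label{prop:hopf}
If $u_i$ collapse onto $S$, then there is $C$ such that $\eta_i\leq C\delta_i^2$ for large $i$.
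\end{prop}

\begin{proof}
Only (C2) needs a proof. If the claim fails, then along a subsequence $\eta_i>0$, $\delta_i^2/\eta_i\to0$, and $\Psi_i/\eta_i$ converges smoothly on all of $\Sigma$ to a nonzero $\psi\in\mathcal H(\Sigma)$. Lemma \ref{lem:stress} gives
\begin{equation}\label{eqn:psizero}
\int_\Sigma\ip{\Theta_i^*\Lie_{X_i}g_i,\psi}\to0
\end{equation}
for every sequence of divergence free fields $X_i$ that is bounded in $C^1$. The integrands are uniformly bounded.

{\bf Case 1:} $u_\infty$ is nonconstant. Then it is a cover $f:\Sigma\to S$. By dominated convergence, $\int_S\ip{\Lie_Xg,f_*\psi}=0$ for all divergence free $X$. The fields $X_r$ in Lemma \ref{lem:residue} can be chosen divergence free, by cutting off a linear stream function at scale $r$. So $f_*\psi$ is bounded, contrary to (G1).

{\bf Case 2:} $u_\infty$ is a constant $p\in S$. Then $P_0\neq\emptyset$. We rescale the target. Fix a closed disk $D\subset\Sigma\setminus P_0$ with center $x_0$, and put
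\[
p_i=u_i(x_0),\qquad d_i=\dist(u_i,p_i),\qquad\epsilon_i=\max_Dd_i .
\]
Then $\epsilon_i\to0$. Interior estimates give $\abs{du_i}\leq C\epsilon_i$ on a smaller disk. Since $\mathcal H(\Sigma)$ is finite dimensional,
\begin{equation}\label{eqn:etaeps}
0<\eta_i\leq C\epsilon_i^2 .
\end{equation}

{\it Step 1: energy growth.} Let $\chi$ be nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $r$ below a fixed small radius put $I(r)=\int\chi(d_i/r)\abs{du_i}^2$. Multiply the inequality $\triangle(d_i^2/2)\geq(1-Cd_i^2)\abs{du_i}^2$ by $\chi(d_i/r)$ and integrate. Since $\abs{\nabla d_i}^2\leq\frac12\abs{du_i}^2+\abs{\Psi_i}$, we get
\[
(1-Cr^2)I(r)\leq\tfrac12rI'(r)+C\eta_i .
\]
So $(e^{Cr^2}r^{-2}I)'\geq-C'\eta_ir^{-3}$. Integrating and using \eqref{eqn:etaeps},
\begin{equation}\label{eqn:growth}
\int_{\{d_i\leq r\}}\abs{du_i}^2\leq Cr^2\qquad\text{for }r\geq\epsilon_i .
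\end{equation}

{\it Step 2: a pointwise bound.} For small $t$ let $\Sigma_t=\{\dist(\cdot,P_0)\geq t\}$. For large $i$, the function $d_i^2$ is subharmonic on $\Sigma_t$. Suppose that $x\in\Sigma_{2t}$ and $d_i(x)>M\epsilon_i$ with $M\geq2$. By the maximum principle, $x$ is joined to $\partial\Sigma_t$ by a path on which $d_i>M\epsilon_i$. The function
\[
\xi=\min\{\log^+(d_i/\epsilon_i),\log M\}
\]
vanishes on $D$ and equals $\log M$ on this path. The capacity in $\Sigma$ between $D$ and a continuum of diameter at least $t$ is at least $c/\abs{\log t}$. Summing \eqref{eqn:growth} over dyadic values of $r$, we obtain
\[
\frac{c(\log M)^2}{\abs{\log t}}\leq\int_\Sigma\abs{\nabla\xi}^2\leq C\log M .
\]
Hence $d_i\leq t^{-C}\epsilon_i$ on $\Sigma_{2t}$ for large $i$, with $C$ independent of $t$.

{\it Step 3: the limit.} By Step 2, a subsequence of $\epsilon_i^{-1}\exp_{p_i}^{-1}u_i$ converges locally smoothly on $\Sigma\setminus P_0$ to a harmonic function $w$ with values in $T_pN$. It has polynomial growth at $P_0$, with $w(x_0)=0$ and $\max_D\abs w=1$. Since $\int\abs{\nabla B_i}^2=o(\epsilon_i^2)$, it takes values in $T_pS\cong\mathbb C$.

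The forms $\alpha=\partial w$ and $\beta=\partial\bar w$ are meromorphic, and $\alpha+\bar\beta=dw$. Their product is the limit of the Hopf differentials of $u_i$ divided by $\epsilon_i^2$. By \eqref{eqn:etaeps}, it is holomorphic on all of $\Sigma$. By (G2), $\alpha=0$ or $\beta=0$. So $w$ extends to a cover of $\mathbb C\cup\{\infty\}$.

Let $X$ be a compactly supported divergence free field on $\mathbb C$. In normal coordinates $y$ of $(S,g_i)$ centered at $A_i(x_0)$, let $X_i$ be $\epsilon_iX(y/\epsilon_i)$ divided by the area density. These fields are divergence free and bounded in $C^1$. By \eqref{eqn:psizero} and dominated convergence,
\[
\int_{\mathbb C}\ip{\Lie_Xg_{\mathbb C},w_*\psi}=0 .
\]
By Lemma \ref{lem:residue}, $w_*\psi$ has no pole in $\mathbb C$ and at most a simple pole at infinity. A nonzero meromorphic quadratic differential on the sphere has at least four poles, counted with multiplicity. So $w_*\psi=0$, contrary to (G1).
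\end{proof}

\subsection{The limit Jacobi field}

The next result contains Theorem \ref{thm:obstruction}(2).

\begin{thm}\label{thm:limit}
Suppose that $u_i$ collapse onto $S$ and that no $u_i$ maps into $S$. Then $0\in\Bal(S)$ in case (C1), and $0\in\Bal(S,\Sigma)$ in case (C2).
\end{thm}

\begin{proof}
Pass to a subsequence as in Theorem \ref{thm:tree} and write $f=\hat u$. Let $Z$ consist of $f(P)$ and the branch values of $f$. We have $\delta_i>0$, $\delta_i\to0$ by \eqref{eqn:global}, and $\eta_i\leq C\delta_i^2$.

{\it Step 1: convergence away from $Z$.} Let $K\subset S\setminus Z$ be a compact domain. By (T1) and (T2), we can adjust $\iota_i$ by maps converging to the identity so that it identifies $f^{-1}(K)$ with $A_i^{-1}(K)$ and $A_i\circ\iota_i=f$ there. Then $u_i$ parametrizes the graph of $B_i$ over $f^{-1}(K)$, and $B_i\to0$ smoothly.

The second fundamental form of the graph is traceless for the conformal structure of the domain, because $u_i$ is harmonic. This structure differs from the induced one by $O(\eta_i)$ in every $C^k$ norm. So the mean curvature of the graph is $O(\delta_i^2)$ in every $C^k$ norm. Since $S$ is minimal, this reads $L_iB_i=O(\delta_i^2)$, with linear operators $L_i$ converging smoothly to $L$.

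By elliptic estimates, a subsequence of $B_i/\delta_i$ converges locally smoothly away from $f^{-1}(Z)$ to a solution $\varphi$ of \eqref{eqn:eigen} with $\lambda=0$. It has finite Dirichlet energy. Since points have zero capacity, it extends to a weak, hence smooth, solution on $\hat\Sigma$.

{\it Step 2: no concentration in the generalized neck domains.} Let $\chi$ equal one near $z\in Z$ and be supported in a small disk around $z$. By \eqref{eqn:local},
\[
\limsup_{i\to\infty}\delta_i^{-2}\int(\chi\circ A_i)^2Q_i\leq C\int_{\hat\Sigma}\abs\varphi^2\abs{\nabla(\chi\circ f)}^2\leq C\norm\varphi_\infty^2\int_S\abs{\nabla\chi}^2 .
\]
The last integral is arbitrarily small for a logarithmic cutoff. So, for the disks $D_r$ of radius $r$ around $z$,
\begin{equation}\label{eqn:noconc}
\lim_{r\to0}\limsup_{i\to\infty}\delta_i^{-2}\int_{A_i^{-1}(D_r)}Q_i=0 .
\end{equation}
It follows that $\int\abs{\nabla\varphi}^2+\abs\varphi^2\abs{df}^2=1$, so $\varphi\not\equiv0$. It also follows that
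\begin{equation}\label{eqn:L2}
\lim_{i\to\infty}\delta_i^{-2}\int_{A_i^{-1}(D_r)}\abs{B_i}^2\abs{du_i}^2=\int_{f^{-1}(D_r)}\abs\varphi^2\abs{df}^2\leq Cr^2 .
\end{equation}

{\it Step 3: balancing.} Choose a complex coordinate at $z\in Z$ with $g=e^{2\theta}\abs{d\zeta}^2$, $\theta(0)=0$ and $d\theta(0)=0$. For a real linear function $\ell$ and a standard cutoff $\chi$, put
\[
X_r=e^{-2\theta}\nabla^\perp\big(\chi(\abs\zeta/r)\,\ell(\zeta)\big),
\]
where $\nabla^\perp$ is the rotated Euclidean gradient. This field is divergence free and satisfies the bounds of Lemma \ref{lem:residue}. Its value at $z$ is arbitrary, and for small $r$ the tensor $\Lie_{X_r}g$ vanishes at every point of $Z$.

Apply Lemma \ref{lem:stress}, divide by $\delta_i^2$, and let $i\to\infty$ with $r$ fixed. By Step 1 and \eqref{eqn:noconc}, the term with $T(B_i)$ tends to $\int\ip{\Lie_{X_r}g,f_*T(\varphi)}$.

The term with $\Psi_i$ is absent in case (C1), and we put $\psi=0$. In case (C2), a subsequence of $\Psi_i/\delta_i^2$ converges smoothly on $\Sigma$, so dominated convergence applies. If $u_\infty$ is nonconstant, call the limit $\psi$; the term tends to $\int\ip{\Lie_{X_r}g,f_*\psi}$. If $u_\infty$ is constant, its value lies in $Z$ by (T2). The term then tends to zero, and we put $\psi=0$.

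We have $\norm{X_r}_{C^1}\leq C/r$. By the Cauchy--Schwarz inequality, \eqref{eqn:noconc} and \eqref{eqn:L2}, the right hand side in Lemma \ref{lem:stress} contributes at most $Cr^{-1}\cdot r\cdot o(1)$ as $r\to0$. Therefore
\[
\lim_{r\to0}\int_S\ip{\Lie_{X_r}g,f_*(T(\varphi)-\psi)}=0 .
\]
By Lemma \ref{lem:residue}, $f_*(T(\varphi)-\psi)$ is bounded near each $z\in Z$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Generic metrics allow no collapse}

By the implicit function theorem, a nondegenerate minimal surface has a locally unique continuation to nearby metrics. By second countability, there are countably many open sets $\mathcal U_a\subset\mathcal M$ and such continuations $S_a(h)$, $h\in\mathcal U_a$, which together contain every nondegenerate minimal surface of every metric.

Fix $a$, an integer $\Lambda$, and one of the following classes of maps:

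(1) minimal maps of genus at most $\gamma$, for a given $\gamma$;

(2) nonconstant harmonic maps from a given general $\Sigma$, if $S_a$ is a sphere or a projective plane.

Call $h\in\mathcal U_a$ \emph{bad} if there are $h_i\to h$ and maps $u_i$ in this class for the metric $h_i$, such that
\[
E(u_i)\leq\Lambda,\qquad\eta(u_i)\to0,\qquad\sup\dist(u_i,S_a(h))\to0,
\]
and the image of $u_i$ is not contained in $S_a(h_i)$.

\begin{lem}\label{lem:bad}
The set of bad metrics is nowhere dense.
\end{lem}

\begin{proof}
It is closed in $\mathcal U_a$ by a diagonal argument. If $h$ is bad, we may pull back by diffeomorphisms converging to the identity to arrange $S_a(h_i)=S_a(h)$. Theorem \ref{thm:limit} then shows that $0$ lies in $\Bal(S_a(h))$, respectively in $\Bal(S_a(h),\Sigma)$.

Now take any $h\in\mathcal U_a$ and put $S=S_a(h)$. Let $\rho$ be a smooth function equal to $\frac12\dist(\cdot,S)^2$ near $S$, and put $h_s=(1+s\rho)h$. The $1$-jet of the metric along $S$ is unchanged. So $S_a(h_s)=S$ for small $s$, with the same induced metric and normal connection. The area element of the graph of $B$ is multiplied by $1+s\abs B^2/2$, so the Jacobi operator becomes $L+s$.

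If $h_s$ is bad, then $-s$ lies in the set $\Bal(S)$, respectively $\Bal(S,\Sigma)$, of the metric $h$. By Proposition \ref{prop:sard}, there are arbitrarily small $s$ for which $h_s$ is not bad.
\end{proof}

\subsection{Proof of Theorem \ref{thm:finite}}

Let $h$ satisfy Theorem \ref{thm:MW} and avoid the bad sets of class (1) for all $a$, $\gamma$ and $\Lambda$. Such metrics are residual, hence dense. It suffices to prove the conclusion in a neighborhood of $h$.

List the distinct minimal surfaces of $h$ as $S_1(h),S_2(h),\dots$, with one continuation for each. The list may be finite or empty. We claim that there are $k$ and a neighborhood of $h$ such that, for $h'$ in it, every minimal map with the given bounds has image in one of $S_1(h'),\dots,S_k(h')$.

If not, there are $h_i\to h$ and $h_i$-minimal maps $u_i$ with these bounds whose images lie in no $S_a(h_i)$ with $a\leq i$. Take a limit $\hat u$ as in Theorem \ref{thm:tree}. By Theorem \ref{thm:MW}, each component of $\hat u$ covers a minimal surface, and distinct minimal surfaces are disjoint. The image of $\hat u$ is connected, so it is a single $S_a(h)$. Thus $h$ is bad, a contradiction.

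The surfaces $S_1(h'),\dots,S_k(h')$ are disjoint for $h'$ near $h$. A minimal map with image in one of them is a branched cover of it. \qed

\subsection{Proof of Theorem \ref{thm:main}}

Harmonic spheres are weakly conformal, so for $\gamma=0$ Theorem \ref{thm:finite} shows that a subsequence of $u_i$ consists of covers of one minimal surface $S$. This $S$ is a sphere or a projective plane. We now reach the same conclusion for $\gamma\geq1$.

Choose $\Sigma$ general and as in Proposition \ref{prop:miss} of the appendix. Choose $h$ as in that proposition and in Theorem \ref{thm:MW}, and outside all the bad sets of class (2) for $\Sigma$. These are generic conditions.

Apply Theorem \ref{thm:tree}. By (U2) there is at least one bubble, and each bubble covers a minimal surface. If $u_\infty$ is nonconstant, its image meets the image of a bubble, because $\hat u(\hat\Sigma)$ is connected. By Proposition \ref{prop:miss}, $u_\infty$ is then weakly conformal. So all components of $\hat u$ are minimal maps, and they cover a single minimal surface $S$. It is covered by a sphere, so it is a sphere or a projective plane.

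We have $\Psi(u_i)\to\Psi(u_\infty)=0$ away from $P_0$. Since $\mathcal H(\Sigma)$ is finite dimensional, $\eta(u_i)\to0$. As $h$ is not bad, $u_i$ maps into $S$ for large $i$. Then $\delta_i=0$, and Proposition \ref{prop:hopf} gives $\eta_i=0$. So $u_i$ is a cover of $S$.

In either case, let $\omega:S^2\to S$ be a conformal universal covering. Since $\Sigma$ is oriented, each $u_i$ lifts to a holomorphic or antiholomorphic map $f_i:\Sigma\to S^2$. After passing to a subsequence, and composing $\omega$ with a reflection if needed, all $f_i$ are holomorphic. \qed

\section{An application}\label{sec:app}

We prove Corollary \ref{cor:spheres}. Let $h$ satisfy Theorem \ref{thm:finite} for $\gamma=0$ and every integer $\Lambda$. Then the nonconstant harmonic spheres with energy at most $\Lambda$ are covers of finitely many disjoint spheres and projective planes $S_a$. Let $\omega_a:S^2\to S_a$ be conformal universal coverings.

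If $S_a$ is a sphere, its covers by $S^2$ are uniquely of the form $\omega_a\circ f$, with $f$ holomorphic or antiholomorphic. If $S_a$ is a projective plane, each cover has two lifts, and exactly one is holomorphic. Conversely, all these maps are harmonic, and a $d$-sheeted $f$ gives energy $dE(\omega_a)$. So each pair $(a,d)$ with $dE(\omega_a)\leq\Lambda$ contributes two copies of $\mathrm{Rat}_d$ in the first case and one in the second. In particular, only finitely many energies lie below $\Lambda$. \qed

\appendix
\section{Some transversality results}

Throughout the appendix, $n\geq5$ and $\gamma\geq1$. Our aim is the following.

\begin{prop}\label{prop:miss}
For a generic $\Sigma$ of genus $\gamma$, the following holds for a generic $h$. A harmonic map $\Sigma\to N$ that is not weakly conformal meets no minimal surface.
\end{prop}

We first count jets. For the related fact that generic metrics have no totally geodesic submanifolds of dimension at least two, see \cite{MW}.

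\begin{lem}\label{lem:rank}
For a generic $h$ and every embedded disk in $N$, there is at most one unoriented conformal structure on the disk for which the inclusion is harmonic.
\end{lem}

\begin{proof}
The inverse metric of such a structure lies in the kernel of $\II:\mathrm{Sym}^2T\to\nu$. So it suffices to exclude disks on which $\II$ has constant rank $0$ or $1$. Each of these conditions has codimension at least $2(n-3)$ among linear maps $\Real^3\to\Real^{n-2}$. It therefore imposes at least $2(n-3)\binom{k+2}2$ independent conditions on the $k$-jet of $\II$.

This jet is determined by the $(k+1)$-jet of $h$ and the $(k+2)$-jet of the disk, and it depends submersively on the former. Indeed, if the disk is $\{y=0\}$ in coordinates $(x,y)$, then adding $y^bp_{b\alpha\beta}(x)$ to $h_{\alpha\beta}$ changes $\II^a_{\alpha\beta}$ by $-\frac12h^{ab}p_{b\alpha\beta}$. The jets of disks through a point depend on at most $(n-2)\binom{k+4}2$ parameters. So the exceptional jets of metrics lie in a set, semialgebraic in charts, of codimension at least
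\[
2(n-3)\binom{k+2}2-(n-2)\binom{k+4}2 .
\]
Since $n\geq5$, this exceeds $n$ for large $k$. Thom's transversality theorem finishes the proof.
\end{proof}

A point $y$ is an \emph{injective point} of $u$ if $du(y)$ is injective and $u^{-1}(u(y))=\{y\}$. These points form an open set. Consider the condition

(G3) $\Sigma$ has no holomorphic map onto a surface of positive genus that has an anticonformal involution; if $\gamma\geq2$, it also has no holomorphic map of degree greater than one onto a surface of positive genus.

This condition is generic. Surfaces with an anticonformal involution lie on countably many submanifolds of half the dimension. The tori isogenous to a given one form an orbit of the countable group $GL_2^+(\mathbb Q)$. For $\gamma\geq2$, the covers in question depend on at most $2\gamma-2<3\gamma-3$ complex parameters.

\begin{lem}\label{lem:injective}
Assume (G3) and the conclusion of Lemma \ref{lem:rank}. Let $u:\Sigma\to N$ be harmonic and not weakly conformal. Then $u$ maps onto a closed geodesic, or its injective points are dense, or $\gamma=1$ and $u$ is an isogeny followed by a harmonic map with dense injective points.
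\end{lem}

\begin{proof}
By \cite[Theorem 3]{Sam}, either $u$ maps onto a closed geodesic, or $du$ has rank two on an open dense set. Assume the latter. The image of the singular set is compact and has zero area. A point of $u(\Sigma)$ outside this image has finitely many preimages, and $u$ is an embedding near each. So if the injective points are not dense, two disjoint open sets are embedded with the same image. By Lemma \ref{lem:rank}, the transition map is conformal or anticonformal.

Sagman's theorem \cite[Theorem 1.1]{Sag} says that $u$ then factors through a holomorphic map onto a Riemann surface, or a dianalytic map onto a Klein surface, which identifies the two open sets. If the quotient is nonorientable or has boundary, the map lifts to a holomorphic map onto its complex double, which has an anticonformal involution. The quotient, respectively its double, carries a nonzero Hopf differential and so has positive genus.

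By (G3), the only possibility is an isogeny of tori of degree at least two. We repeat the argument on the quotient. This stops because the total degree is bounded by the cardinality of a finite fiber of $u$.
\end{proof}

We use the following form of the Sard--Smale argument. Let $\mathcal P$ be open in a separable Fr\'echet space and let $\mathcal X$ be a second countable Banach manifold. Let $F$ be a section of a Banach bundle over $\mathcal P\times\mathcal X$. Assume that $F$ is $C^1$ along $\mathcal X$ and along finite dimensional affine subspaces of $\mathcal P$, that it and these derivatives are continuous on $\mathcal P\times\mathcal X$, and that $F(p,\cdot)$ is Fredholm of index $d$.

\begin{lem}\label{lem:smale}
The zeros of $F$ at which the full linearization has a cokernel of dimension $c<-d$ project to a meager subset of $\mathcal P$.
\end{lem}

\begin{proof}
At such a zero, choose a finite dimensional space $Y$ of parameter directions that, together with $T\mathcal X$, gives the whole image of the linearization. Compose $F$ with a projection onto this image. Locally, for each nearby $p$, the zeros in $(p+Y)\times\mathcal X$ then lie in a $C^1$ manifold of dimension $\dim Y+d+c<\dim Y$. So the nearby zeros project to a set without interior. Fredholm maps are locally proper, so the zeros in a small closed neighborhood project to a closed set. Countably many such neighborhoods suffice.
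\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:miss}]
By Theorem \ref{thm:MW}, it suffices to treat one family $S=S_a(h)$. We may assume the conclusion of Lemma \ref{lem:rank}.

{\it Step 1: closed geodesics.} For a generic metric, the only periodic Jacobi fields along a closed geodesic $\sigma$ are the multiples of $\sigma'$ \cite{Ano}. The geodesic equation with the constraint $\sigma(0)\in S$ has index $2-n$. Take a disk in $S$ that misses $\sigma$. Conformal variations of $h$ near this disk leave the geodesic equation unchanged, and produce any variation of the mean curvature of $S$ supported in the disk. The resulting motion of $S$ has an arbitrary normal value at $\sigma(0)$. Otherwise a Green section of $L$ with pole at $\sigma(0)$ would vanish on the disk, contrary to unique continuation. So the cokernel has dimension at most one. By Lemma \ref{lem:smale}, generically no closed geodesic meets $S$.

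{\it Step 2: the cokernel for surfaces.} Take as parameters $h$ and the conformal structure of $\Sigma$, the latter in a local slice for Teichm\"uller space. The harmonic map equation on $W^{3,p}(\Sigma,N)$, $p>2$, has index zero. Add one of the constraints
\[
\text{(a)}\quad du(x)=0,\qquad\qquad\text{(b)}\quad u(x)\in S.
\]
For $\gamma\geq2$, the point $x\in\Sigma$ is a variable. For $\gamma=1$ we fix $x$, which loses nothing because of the translations. By invariance under diffeomorphisms, the image of the linearization contains the effect of every variation of the metric of $\Sigma$.

Let $u$ be a solution with dense injective points and Hopf differential $\Phi\neq0$. An element of the cokernel consists of a distributional section $V$ of $u^*TN$ and a multiplier for the constraint. Varying $u$ shows that $V$ is an integrable Jacobi field on $\Sigma\setminus\{x\}$ and that it determines the multiplier. In case (b), $V$ grows at most logarithmically at $x$.

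By Lemma \ref{lem:rank}, no open set is immersed into $S$, since $u$ would be conformal there. So there is a disk $U$ of injective points, avoiding $x$ and the zeros of $\Phi$, whose image avoids $S$. Extend $V|_U$ to a vector field near $u(U)$. Varying $h$ by a tensor $k$ supported there gives
\[
\int_U\tr u^*(\Lie_Vk)=0 .
\]
Taking $k=\chi h$, with $\chi$ vanishing on $u(U)$, shows that $V$ is tangential, say $V=du(Y)$. Then $\int_U\tr\Lie_Y\kappa=0$ for all compactly supported symmetric tensors $\kappa$, so $Y$ is holomorphic. Varying the metric of $\Sigma$ in $U$ gives $\Lie_Y\Phi=0$. In a complex coordinate, this says that $\Phi Y^2$ is constant. By unique continuation, the cokernel has real dimension at most two.

Suppose that $\gamma\geq2$ and that $V\neq0$ in case (b). The field $Y=c\,\Phi^{-1/2}$ continues analytically along all paths that avoid $x$ and the zeros of $\Phi$. The identity $V=du(Y)$ persists, since both sides are Jacobi fields. Let $y$ be a zero of $\Phi$. Near $y$, $\abs Y$ grows at least like $\dist(\cdot,y)^{-1/2}$, and the line spanned by $Y$ takes every direction. Since $V$ grows at most logarithmically, $du(y)=0$.

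{\it Step 3: conclusion.} Let $\gamma\geq2$. Problem (a) has index $2-2n<-2$. By Lemma \ref{lem:smale}, for generic $(\Sigma,h)$ the differential of a map as in Step 2 has no zeros. For such maps, problem (b) has zero cokernel and index $4-n<0$. If $\gamma=1$, problem (b) has index $2-n<-2$ and a cokernel of dimension at most two. So in all cases, for generic $(\Sigma,h)$, no map as in Step 2 meets $S$.

By the Kuratowski--Ulam theorem, for generic $\Sigma$ this holds for generic $h$. We also require (G3), and for $\gamma=1$ we require the preceding statement for all the countably many tori isogenous to $\Sigma$. Lemma \ref{lem:injective} and Step 1 now finish the proof.
\end{proof}

\end{document}
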